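# Which metric spaces carry a sub-Gaussian diffusion?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete, doubling, quasiconvex metric space carries, for every β > 2, a doubling measure and a symmetric diffusion with two-sided sub-Gaussian heat kernel estimates of walk dimension β. No symmetry, self-similarity or analytic hypothesis is assumed. Doubling and quasiconvexity are also necessary, and β = 2 is impossible in general. More generally, we determine the set of walk dimensions of an arbitrary complete metric space, up to its endpoint. It follows that a complete connected doubling space carries a diffusion satisfying the Harnack inequality if and only if it has bounded turning.

## 1. Introduction

Heat kernel estimates for subordinated processes, such as those of Grzywny and Trojan [GT], start from a Markov process on the space that already has good estimates, typically sub-Gaussian ones. Much of analysis on fractals starts from the same hypothesis. We determine the metric spaces on which it can be met.

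A *diffusion* on a locally compact separable metric space $(X,d)$ is a strongly local regular symmetric Dirichlet form on $L^2(X,\mu)$, where $\mu$ is a Radon measure of full support. Write $V(x,r)=\mu(B(x,r))$. For $\beta\ge2$, the diffusion satisfies **HK(β)** if $\mu$ is doubling and there is a continuous heat kernel such that, for all $t>0$,

$$p_t(x,y)\le \frac{C}{V(x,t^{1/\beta})}\exp\Big(-c\Big(\frac{d(x,y)^\beta}{t}\Big)^{1/(\beta-1)}\Big), \tag{1.1}$$

$$p_t(x,y)\ge \frac{c}{V(x,t^{1/\beta})}\quad\text{when } d(x,y)\le c\,t^{1/\beta}. \tag{1.2}$$

The estimates are *two-sided* if the reverse of (1.1) also holds, with other constants.

An *$r$-chain* is a finite sequence of points with consecutive distances at most $r$. Let $N_r(x,y)$ be the least number of steps in an $r$-chain from $x$ to $y$. Define

$$\theta(X)=\inf\big\{\theta:\ \exists C\ \ N_r(x,y)\le C\,(d(x,y)/r)^\theta\ \text{ whenever } 0<r\le d(x,y)\big\}\in[1,\infty].$$

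A metric space is *doubling* if each ball is covered by a bounded number of balls of half the radius. All spaces are assumed to have at least two points.

**Theorem 1.** *Let $X$ be a complete metric space.*

*(a) If $X$ is doubling and $\beta>2\theta(X)$, then $X$ carries a diffusion satisfying HK(β).*

*(b) If $X$ carries a diffusion satisfying HK(β), then $X$ is doubling and $\beta\ge2\theta(X)$.*

Part (a) is the new result. Part (b) is due to Murugan [Mu1].

A space is *quasiconvex* if any two points $x,y$ are joined by a curve of length at most $Cd(x,y)$. It has *bounded turning* if they lie in a continuum of diameter at most $Cd(x,y)$.

**Corollary 2.** *For a complete metric space the following are equivalent.*

1. *It is doubling and quasiconvex.*
2. *It carries a diffusion with two-sided HK(β) for some $\beta\ge 2$.*
3. *It carries such a diffusion for every $\beta>2$.*

**Corollary 3.** *For a complete connected doubling space $X$ the following are equivalent.*

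1. *$X$ has bounded turning.*
2. *$\theta(X)<\infty$.*
3. *$X$ carries a diffusion satisfying HK(β) for some $\beta$.*
4. *$X$ carries a diffusion satisfying the scale-invariant elliptic Harnack inequality.*

For example, these conditions hold for the visual boundary of every one-ended hyperbolic group, since it is doubling and has bounded turning [BK].

**Corollary 4.** *Let $G$ be an infinite connected graph whose graph metric is doubling, and let $\beta>2$. There are conductances on the edges of $G$, uniformly comparable on adjacent edges and with doubling volume, whose random walk is sub-Gaussian. That is, $p_n$ satisfies (1.1), and $p_n+p_{n+1}$ satisfies the reverse bound for $n\ge d(x,y)\vee1$.*

**Corollary 5.** *Let $X$ be an unbounded complete doubling space of bounded turning. For every $\alpha>0$ there are a doubling measure and a symmetric jump process on $X$ with heat kernel*

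$$q_t(x,y)\asymp\min\Big\{\frac1{V(x,t^{1/\alpha})},\ \frac{t}{V(x,d(x,y))\,d(x,y)^\alpha}\Big\}.$$

The metric is prescribed in these results, while the measure is constructed and is not canonical. The measure cannot be prescribed as well: Lebesgue measure on $\mathbb R^n$ admits only $\beta=2$ [GHL1]. The endpoint $\beta=2\theta(X)$ is attained on $\mathbb R^n$ but not on the Vicsek tree (Section 8).

### Previous results

Every complete doubling space carries a doubling measure, by Vol'berg–Konyagin [VK] and Luukkainen–Saksman [LS]. Theorem 1 is an analogue for diffusions. To my knowledge, earlier work on sub-Gaussian diffusions is of the following kinds.

* **Constructions using special structure.** These include the gasket [BP], symmetric carpets [BB1, KZ, CQ], and spaces assumed to carry a suitable resistance form or to be conductively homogeneous [Ki1, Ki2].
* **Prescribed exponents.** Barlow [Ba] and Murugan [Mu2] realize all admissible volume and escape-time profiles on spaces built for the purpose. Anttila and Anttila [AA], following an idea of Murugan, realize every $\beta>2$ on the Euclidean interval.
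* **Criteria for a given Dirichlet form.** See [BB2, BBK, GHL2, KM2] and Eriksson-Bique's solution of the resistance conjecture [EB]. For jump processes see [CKW, GT, Mu3]. The range $\alpha<2$ of Corollary 5 is contained in [CKW].
* **Necessary metric conditions.** See [Mu1, BCM]. We prove the converses.

### Method

We approximate $X$ by metric graphs and build a weight on each, from fine scales to coarse ones. The difficulty is that the constants in the Poincaré and cutoff inequalities may deteriorate at every scale.

To prevent this, we concentrate the weight on a sparse network of small *islands* joined by long *bridges*. We give each island mass exactly one and each bridge capacity exactly one. The constants of the previous scale then enter only through errors that vanish as the ratio $M$ of the scales grows. A bridge of length $M^\theta$ has mass $O(M^{2\theta-\beta})$, which explains the condition $\beta>2\theta$.

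Multiscale periodic potentials were used to slow down Euclidean diffusions by Ben Arous and Owhadi [BO]. Our use of capacity minimizers as cutoff functions is related to [EB]. The final limit argument is similar to A. Chen's [Ch].

## 2. Preliminaries and the renormalization step

Write $\Gamma(f)$ for the energy measure of $f$. Consider the following conditions, required for all balls and all $f$ in the domain of the form, with fixed $C$ and $A$.

**PI(β):** $\ \inf_a\int_{B(x,r)}|f-a|^2d\mu\le Cr^\beta\,\Gamma(f)(B(x,Ar))$.

**CS(β):** There is a continuous $\chi$ in the domain, independent of $f$, with $1_{B(x,r)}\le\chi\le1_{B(x,Ar)}$ and
$$\int f^2d\Gamma(\chi)\le C\,\Gamma(f)(B(x,Ar))+Cr^{-\beta}\int_{B(x,Ar)}f^2d\mu .$$

The versions of CS(β) for general annuli follow from this one by taking maxima of cutoffs over a cover by small balls, and by the self-improvement in [AB]. We use the following known theorem. See [BB2, BBK, BGK], [GHL2, Theorem 1.2], and [KM2, Theorem 4.5], which includes bounded spaces.

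**Theorem A.** *A diffusion with doubling measure on a complete metric space satisfies HK(β) if and only if it satisfies PI(β) and CS(β). In that case it is conservative and satisfies the parabolic and elliptic Harnack inequalities, so its heat kernel is locally Hölder continuous in all variables. Moreover, annuli of a fixed ratio and of radius $r\ll\operatorname{diam}X$ have capacity comparable to $V(x,r)/r^\beta$. The constants in the conclusions depend only on $\beta$ and the constants in the hypotheses.*

We work with two metric conditions, required for all $0<r\le R$.

**(D)** An $r$-separated subset of a ball of radius $R$ has at most $C_0(R/r)^Q$ points.

**(Ch)** If $d(x,y)\le R$, there is an $r$-chain from $x$ to $y$ in $B(x,C_0R)$ with at most $C_0(R/r)^\theta$ steps.

**Lemma 2.1.** *If $X$ is doubling and $\theta>\theta(X)$, then (D) and (Ch) hold for some $C_0,Q$.*

*Proof.* Condition (D) is standard. Since $\theta>\theta(X)$, there is $b\ge2$ such that, for every $R$, points at distance at most $R$ are joined by an $R/b$-chain with at most $b^\theta$ steps. Refining $k$ times gives an $Rb^{-k}$-chain with at most $b^{k\theta}$ steps. It stays within $\sum_{j\ge1}b^{\theta-j}R$ of $x$. Take the least $k$ with $Rb^{-k}\le r$. ∎

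### Cable spaces

Take a connected locally finite graph with a metric $d$ on its vertices, such that $d\ge1$ for distinct vertices and $d\le3$ for adjacent ones. Replace each edge $uv$ by an interval of length $d(u,v)$. Extend $d$ to the largest metric that is bounded by arc length on each interval. We call the result a *cable space* $Y$. Distances less than 1 are realized by paths.

Until Section 7, $Y$ is a cable space satisfying (D) and (Ch), with $\theta\ge1$ and $\beta>2\theta$. A constant is *structural* if it depends only on $C_0,Q,\theta,\beta$. The letter $L$ denotes structural constants, which may change from line to line. Test functions are locally Lipschitz, and $dy$ is length measure.

Given a positive weight $\omega$, a scale $r$ and a number $A$, put

$$d\Gamma(f)=|f'|^2\omega\,dy,\qquad dm=r^{-\beta}\omega\,dy,\qquad E_x(f)=\int_{B(x,Ar)}e^{-2N_r(x,y)}\,d\Gamma(f)(y).$$

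We call $\omega$ **$(K,A)$-good at scale $r$** if the following hold for all $x$ and $f$.

**(G1)** $m(B(x,r))\ge K^{-1}$ and $m(B(x,10r))\le K$.

**(G2)** $\inf_a\int_{B(x,10r)}|f-a|^2dm\le K E_x(f)$.

**(G3)** There is a test function $\chi_x$, independent of $f$, with $1_{B(x,r)}\le\chi_x\le1_{B(x,2r)}$ and
$$\int f^2d\Gamma(\chi_x)\le K\Big(E_x(f)+\int_{B(x,10r)}f^2dm\Big).$$

**Proposition 2.2.** *There is a structural constant $K_0$ with the following property. Let $K\ge1$, let $M$ be sufficiently large in terms of $K$ and the structural constants, and put $A=M^{\theta+1}$. Suppose that a continuous weight $\omega$ is $(K,A)$-good at a scale $r\ge6$. Then there is a function $\widetilde W>0$ such that $\widetilde W\omega$ is $(K_0,A)$-good at scale $Mr$, and*

$$|\log\widetilde W(x)-\log \widetilde W(y)|\le K_0\,d(x,y)/r\quad\text{when } d(x,y)\le r. \tag{2.1}$$

The essential point is that $K_0$ does not depend on $K$.

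Sections 3–6 prove the proposition. We divide the metric by $r$, keeping the measures $m$ and $\Gamma(f)$ unchanged. Thus the old scale is 1, the new scale is $M$, and edges have diameter at most $1/2$.

The constants $C,c>0$ may depend on $K$ and the structural constants, but not on $M$. The symbol $o(1)$ refers to $M\to\infty$ with these constants fixed, uniformly in everything else. We always take $M$ large, and set
$$D=\lceil(\log M)^2\rceil .$$
Every fixed power of $D$ is then smaller than every positive power of $M$, and $M^Le^{-D/4}=o(1)$.

## 3. Discretization at the old scale

Let $Z$ be a maximal $1/2$-separated subset of $Y$. Join distinct points of $Z$ at distance at most 3. Let $\rho$ be the resulting graph metric, with closed balls $B_\rho$.

Assign each closed edge of $Y$ to some $z\in Z$ for which it lies in $B(z,1)$. The *cell* $[z]$ is the union of the edges assigned to $z$, and $[U]=\bigcup_{z\in U}[z]$. Distinct cells overlap only in null sets, and only when their indices are adjacent. We regard functions on $Z$ as functions on $Y$ that are constant on cells.

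By (D), and by moving the points of a 1-chain to nearby points of $Z$,

$$d\le3\rho,\qquad |B_\rho(z,n)|\le L(n+1)^Q,\qquad \rho(z,u)\le N_1(z,y)+1\ \text{ for } y\in[u]. \tag{3.1}$$

Likewise, if $z,z'\in Z$ and $d(z,z')\le R$ with $R\ge1$, then (Ch) gives a path from $z$ to $z'$ in $Z\cap B(z,LR)$ with at most $LR^\theta$ vertices.

Let $f_z$ be the $m$-average of $f$ on $B(z,1)$, and put
$$\nu=m+\sum_{z\in Z}\Gamma(\chi_z),\qquad g(z)=g_f(z)=\sum_{\rho(z',z)\le1}E_{z'}(f).$$

If $\rho(z,z')\le1$, then (G1) and (G2) give $\int_{B(z',10)}|f-f_z|^2dm\le CE_{z'}(f)$. For all other $z'$, the function $\chi_{z'}$ vanishes on $[z]$. Applying (G3) to $1$ and to $f-f_z$, we obtain

$$\nu([z])\le C,\qquad \int_{[z]}|f-f_z|^2d\nu\le Cg(z),\qquad |f_z-f_{z'}|^2\le Cg(z)\ \text{ if }\rho(z,z')=1. \tag{3.2}$$

Hence, for a finite connected set $P\subset Z$,

$$|f_z-f_{z'}|^2\le C|P|\sum_{y\in P}g(y)\qquad(z,z'\in P). \tag{3.3}$$

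By (3.1),

$$g(z)\le L\sum_{u\in Z}e^{-2\rho(z,u)}\,\Gamma(f)\big([u]\cap B(z,A+3)\big). \tag{3.4}$$

For $u:Z\to\mathbb R$, define the test function $\bar u=\sum_z u(z)\chi_z/\sum_z\chi_z$. The denominator is at least 1. On $[z]$, the function $\bar u$ is a convex combination of the values of $u$ on $B_\rho(z,1)$, and

$$d\Gamma(\bar u)\le L\max_{\rho(z',z)\le1}|u(z')-u(z)|^2\,d\nu. \tag{3.5}$$

We also need a Hardy inequality.

**Lemma 3.1.** *Let $a,b\ge0$ be functions on $Z$, and let $U,U'\subset Z$. Suppose each $z\in U$ is given a path $z=z_0,\dots,z_k=z^*$ in $U'$ with $a(z)\le Ce^{-p/2}b(z_p)$ for all $p$. Then*
$$\sum_{z\in U}a(z)\int_{[z]}|f-f_{z^*}|^2d\nu\le C\sum_{y\in U'}b(y)g(y).$$

*Proof.* By (3.2) and Cauchy–Schwarz, the integral is at most $C\sum_pe^{p/4}g(z_p)$. For given $y$ and $p$, at most $L(p+1)^Q$ points $z$ have $z_p=y$. Finally, $\sum_p(p+1)^Qe^{-p/4}<\infty$. ∎

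## 4. Islands and bridges

Call a path $(x_0,\dots,x_\ell)$ in $Z$ *taut* if $\rho(x_i,x_j)=|i-j|$ whenever $\rho(x_i,x_j)\le M^{1/4}$. Taut paths are simple, and their subpaths are taut.

**Lemma 4.1.** *There exist a set of* centers *$v\in Z$, integers $D^2\le\sigma_v\le D^L$, and a simple graph on the centers, with the following properties. Put $I_v=B_\rho(v,\sigma_v)$, the* island *at $v$. Each edge $e=vv'$ has a taut path $P_e$ from $I_v$ to $I_{v'}$, its* bridge, *and:*

**(S1)** *Every ball of radius $M/10$ in $Y$ contains at least one and at most $L$ centers. Distinct centers satisfy $\rho(v,v')>D\max(\sigma_v,\sigma_{v'})$.*

**(S2)** *$|P_e|\le LM^\theta$, and $P_e$ has $d$-diameter at most $M/25$.*

**(S3)** *$\rho(P_e,P_{e'})>10D$ for $e\ne e'$, and $\rho(P_e,u)>3\sigma_u$ for each center $u\notin e$.*

**(S4)** *Centers at $d$-distance at most $30M$ are joined by at most $L$ edges.*

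*Proof.* **Step 1: roads.** Fix a small structural $\kappa\le1/100$. Call the points of a maximal $\kappa M$-separated subset of $(Z,d)$ *hubs*. Every point of $Y$ is within $2\kappa M$ of a hub.

If $\kappa$ is small enough, distinct hubs $a,b$ with $d(a,b)\le5\kappa M$ are joined by a path in $B(a,M/100)$ with at most $LM^\theta$ vertices. Among all paths from $a$ to $b$, choose one minimizing
$$\sum_ie^{q(x_i)},\qquad q(z)=M^{-2/3}\big(d(a,z)-M/100\big)_+ ,$$
and call it their *road*. Its cost is at most $LM^\theta$. It therefore has at most $LM^\theta$ vertices and lies in $B(a,M/50)$.

A road is simple, and we claim that it is taut. Suppose $1\le k=\rho(x_i,x_j)\le M^{1/4}$ and $j-i>k$. The vertices $x_{i+1},\dots,x_j$ cost at least $(k+1)e^{q(x_i)-3(k+1)M^{-2/3}}$. A geodesic replacement costs at most $ke^{q(x_i)+3kM^{-2/3}}$. This is smaller, because $\log(1+1/k)>9kM^{-2/3}$, which contradicts minimality.

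By (D), we can color the roads with $L$ colors so that distinct roads of the same color are at $d$-distance greater than $M$.

**Step 2: pruning.** Process the roads color by color. We retain certain subpaths, called *segments*, and mark certain vertices. Let $(x_0,\dots,x_\ell)$ be the current road, and call segments of earlier colors *old*. Start at $i=0$.

* If $\rho(x_i,P)\le10D$ for some old segment $P$, let $j\ge i$ be the last index with $\rho(x_j,P)\le10D$. Mark a vertex of $P$ within $10D$ of $x_i$, and one within $10D$ of $x_j$.
* Otherwise, let $j\ge i$ be maximal such that none of $x_i,\dots,x_j$ is within $\rho$-distance $10D$ of an old segment. Retain this subpath as a segment and mark its ends.

Continue from $j+1$ until the road is exhausted. Also mark every hub.

No old segment is used twice for the same road, and two steps of the second kind never follow each other. So a road near $k$ old segments takes at most $2k+1$ steps. By induction on the colors, every road takes at most $L$ steps. Thus each ball of radius $M$ contains at most $L$ marks. Segments from different roads are at $\rho$-distance greater than $10D$.

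Call two marks *linked* if they lie on one segment or are at $\rho$-distance at most $20D+1$. The marks produced by a road form a chain of at most $L$ links between its hubs. Condition (Ch), with step $\kappa M$, now shows that any two marks at $d$-distance at most $30M$ are joined by at most $L$ links.

**Step 3: islands.** There is a structural $n$ such that at most $n$ marks and roads meet any ball of radius $M$. The intervals $(\sigma/2,D\sigma]$, for $\sigma=D^2,D^4,\dots,D^{2n+2}$, are disjoint. For each mark $z$ we can therefore choose one of these values $\sigma_z$ so that

$$\text{no mark or road has $\rho$-distance from $z$ in }(\sigma_z/2,\,D\sigma_z]. \tag{4.1}$$

Well-order the marks so that $\sigma_z$ is nonincreasing. Select $z$ as a center unless it lies in $B_\rho(v,\sigma_v/2)$ for an earlier center $v$. Every mark then lies in some $B_\rho(v,\sigma_v/2)$. Together with (4.1), this gives (S1).

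**Step 4: bridges.** A *span* is a subpath of a road whose ends lie in different islands and whose other vertices lie in no island. Every vertex of a span has $\rho$-distance at least $\sigma_u$ from every center $u$. A span with an end in $I_u$ has length at least $(D-2)\sigma_u$.

Suppose that a span from $I_v$ to $I_{v'}$ contains a vertex $x_k$ within $3\sigma_u$ of a third center $u$. By (4.1), its road contains a vertex $x_j\in B_\rho(u,\sigma_u/2)$. Tautness gives $|j-k|\le4\sigma_u$. Since $x_j$ is outside the span, an end of the span is within $7\sigma_u$ of $u$. This contradicts (S1).

Next suppose that two spans of one road, with index intervals $[a,b]$ and $[a',b']$ where $b\le a'$, come within $\rho$-distance $10D$. Tautness gives $a'-b\le10D$, so $x_b$ and $x_{a'}$ lie in the same island $I_u$. Again the road contains a vertex $x_j\in B_\rho(u,\sigma_u/2)$. We have $|j-b|\le2\sigma_u$, so $a\le j\le b'$. But all vertices with these indices are at distance at least $\sigma_u-10D>\sigma_u/2$ from $u$, a contradiction.

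Join two centers if some span contained in a segment joins their islands, and choose one such span as their bridge. We have proved (S2) and (S3). Linked marks either lie in the same island or lie on a common segment. A segment meets at most $L$ islands and passes between successive ones along spans. This proves (S4). ∎

## 5. The new weight

Call the islands and bridges the *parts*. Write $S_v=I_v$ and $S_e=P_e$, and let $S$ be the union of all parts. Put
$$w_\alpha=e^{-\rho(\cdot,S_\alpha)},\qquad J_v=B_\rho(v,2\sigma_v),\qquad T_e=\{z:\rho(z,P_e)\le3D\}.$$
By (3.1) and (3.2), $\int w_\alpha\,dm\le C|S_\alpha|$. By (S1) and (S3), the sets $[J_v]$ are pairwise disjoint, the sets $[T_e]$ are pairwise disjoint, and $[T_e]$ meets $[J_v]$ only if $v\in e$.

**Islands.** Define $t_v$ by
$$t_v\int w_v\,dm=M^\beta .$$
Since $B(v,1)\subset[I_v]$, we have $M^\beta D^{-L}\le t_v\le KM^\beta$.

**Bridges.** For $e=vv'$, define $t_e$ by

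$$\frac1{t_e}=\min\Big\{\int_{[T_e]}w_e\,d\Gamma(h):\ h=1\text{ on }[J_v],\ h=0\text{ on }[J_{v'}]\Big\}. \tag{5.1}$$

This is a problem on a finite electrical network. It has a minimizer $h_e$, which we extend to a test function on $Y$ with $0\le h_e\le1$.

Write $P_e=(x_0,\dots,x_\ell)$ with $x_0\in I_v$, and let $\sigma=\max(\sigma_v,\sigma_{v'})$. Then

$$J_v\subset B_\rho(x_0,3\sigma),\qquad \rho(x_0,J_{v'})\ge(D-3)\sigma. \tag{5.2}$$

**Lemma 5.1.** $cD\sigma\le t_e\le CM^\theta$.

*Proof.* Put $b=D\sigma/4$ and $u=\min\{1,(2-\rho(x_0,\cdot)/b)_+\}$. By (5.2), $\bar u$ is admissible in (5.1). Only cells with $\rho(x_0,z)\le2b+1$ contribute to its energy. By tautness, a nearest bridge vertex $x_i$ to such a $z\in T_e$ has $i\le3b$. Thus (3.5) gives
$$1/t_e\le Cb^{-2}\sum_{i\le3b}\sum_ze^{-\rho(z,x_i)}\le C/b .$$

For the other bound, let $u$ be the indicator of $\{\rho(\cdot,P_e)\le2D\}$, and put $F=\bar u\,h_e$. Then $F_{x_0}=1$, $F_{x_\ell}=0$, and
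$$\int_Y w_e\,d\Gamma(F)\le2/t_e+C|T_e|e^{-2D}.$$
Since $\sum_ie^{-2\rho(x_i,z)}\le Lw_e(z)$, inequalities (3.3) and (3.4) give
$$1\le C|P_e|\int_Y w_e\,d\Gamma(F)\le CM^\theta/t_e+o(1).\qquad∎$$

In particular, $1\le t_\alpha\le KM^\beta\le e^{D/2}$ for every part. Define
$$W=\max_\alpha t_\alpha w_\alpha,\qquad dm'=M^{-\beta}W\,dm .$$
The function $\log W$ is 1-Lipschitz for $\rho$. Moreover,

$$W=t_ew_e\quad\text{on }T_e\setminus(J_v\cup J_{v'}),\qquad e=vv'. \tag{5.3}$$

Indeed, on this set $t_ew_e\ge e^{-3D}$, while every other part is at $\rho$-distance at least $7D$.

The *mass* of a part is

$$m_\alpha=M^{-\beta}t_\alpha\int w_\alpha\,dm\le CM^{-\beta}t_\alpha|S_\alpha| . \tag{5.4}$$

Islands have mass 1. Bridges have mass at most $CM^{2\theta-\beta}=o(1)$.

Put $d\Gamma_e(u)=1_{[T_e]}t_ew_e\,d\Gamma(u)$ and $\mathcal E_e(u)=\Gamma_e(u)(Y)$. By construction, $\mathcal E_e(h_e)=1$. We have the Caccioppoli inequality

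$$\int u^2d\Gamma_e(h_e)\le4\,\mathcal E_e(u)\quad\text{if $u$ vanishes on $[J_v]$ or on $[J_{v'}]$}. \tag{5.5}$$

In the first case, $u^2h_e$ is an admissible variation in (5.1), so
$$\int_{[T_e]}u^2|h_e'|^2w_e\omega\,dy=-2\int_{[T_e]}u\,h_e\,u'h_e'\,w_e\omega\,dy .$$
Cauchy–Schwarz gives (5.5). In the second case use $1-h_e$.

## 6. The new weight is good

We show that $W\omega$ is $(L,A)$-good at scale $M$. Fix $x\in Y$ and a test function $f$. Put
$$\lambda(y)=e^{-2N_M(x,y)},\qquad E'=\int_{B(x,AM)}\lambda W\,d\Gamma(f).$$
Thus $E'$ is the quantity $E_x(f)$ for the new weight and scale.

By (Ch), $\lambda$ changes by at most a structural factor over $d$-distances at most $LM$. Grouping the steps of a $\rho$-geodesic gives

$$\lambda(z)\le e^{2+8\rho(z,z')/M}\lambda(z'). \tag{6.1}$$

Consequently $\lambda(z)W(z)\le Le^{3\rho(z,u)/2}\lambda(y)W(u)$ for $y\in[u]$. Summing (3.4), and using $2A+3\le AM$, we obtain

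$$\sum_{z\in Z\cap B(x,A)}\lambda(z)W(z)g(z)\le CE'. \tag{6.2}$$

In particular, on any ball $B=B(x,LM)$,

$$\int_BW\,d\Gamma(f)\le LE',\qquad \sum_{z\in Z\cap B}W(z)g(z)\le CE'. \tag{6.3}$$

### 6.1. Bridge estimates with structural constants

**Lemma 6.1.** *For a bridge $e=vv'$ in $B(x,LM)$,*
$$|f_v-f_{v'}|^2\le LE',\qquad \int|f-f_v|^2d\Gamma_e(h_e)\le LE'.$$

*Proof.* We make $f$ constant near both ends of the bridge at a controlled cost. For each integer $j\in[4\sigma,5\sigma]$, let $\zeta_j=\overline{1_{B_\rho(x_0,j)}}$. By (5.2), it equals 1 on $[J_v]$ and 0 on $[J_{v'}]$. Its energy is carried by the cells with $\rho(x_0,z)\in\{j,j+1\}$.

Take such a $z\in T_e$. Put $n=\rho(z,P_e)$ and let $x_i$ be a nearest bridge vertex. Tautness gives $|i-j|\le n+1$. Follow a geodesic from $z$ to $x_i$, and then follow the bridge to $x_j$. This path $(z_p)$ lies in $T_e$, has at most $2n+1$ steps, and satisfies
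$$w_e(z_p)=e^{\min(p,n)}w_e(z)\ge e^{(p-1)/2}w_e(z).$$

Each $z$ occurs for at most two values of $j$. So (3.5), Lemma 3.1 and (6.3) give
$$\sum_j\int|f-f_{x_j}|^2d\Gamma_e(\zeta_j)\le C\sum_{z\in T_e}t_ew_e(z)g(z)\le CE'.$$
There are at least $D^2$ terms, so one of them is at most $o(1)E'$. For that $j$, put $a=f_{x_j}$ and $u_1=\zeta_j(f-a)$. Since $\mathcal E_e(f)\le LE'$ by (6.3),
$$\mathcal E_e(u_1)\le2\,\mathcal E_e(f)+o(1)E'\le LE'.$$

A geodesic from $v$ to $x_0$, followed by $x_0,\dots,x_j$, has at most $7\sigma$ vertices. On it $W\ge\min(t_v,t_e)\ge cD\sigma$. Thus (3.3) and (6.3) give
$$|a-f_v|^2\le CE'/D=o(1)E'.$$

Construct $a'$ and $u_2$ in the same way at the other end. The function $f-u_1-u_2$ equals $a$ on $[J_v]$ and $a'$ on $[J_{v'}]$. By the normalization (5.1),
$$|a-a'|^2\le\mathcal E_e(f-u_1-u_2)\le LE'.$$
This proves the first assertion.

For the second, write $f-a=u_1+(f-a-u_1)$. The first summand vanishes on $[J_{v'}]$ and the second on $[J_v]$. By (5.5), $\int|f-a|^2d\Gamma_e(h_e)\le LE'$. Since $\Gamma_e(h_e)$ has mass 1, we may replace $a$ by $f_v$. ∎

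Choose a center $v_0\in B(x,M/10)$ and put $f_*=f_{v_0}$. By (S4) and Lemma 6.1,

$$|f_v-f_*|^2\le LE'\qquad\text{for all centers }v\in B(x,13M). \tag{6.4}$$

### 6.2. The region away from the network

Let $U=Z\cap B(x,11M)$, so that $B(x,10M)\subset[U]$. For $z\in U$, choose a part $\alpha(z)$ attaining the maximum that defines $W(z)$. Choose a nearest point $z^*\in S_{\alpha(z)}$, and put $n(z)=\rho(z,z^*)$. Since $1\le t_\alpha\le e^{D/2}$,
$$n(z)\le\rho(z,S)+D\le LM^\theta .$$

A geodesic $(z_p)$ from $z$ to $z^*$ therefore stays in $B(x,A/2)$. Along it $W(z_p)\ge e^pW(z)$, and (6.1) gives $\lambda(z_p)\ge L^{-1}e^{-8p/M}$. Lemma 3.1 with $a=W$ and $b=\lambda W$, followed by (6.2), yields

$$\sum_{z\in U}W(z)\int_{[z]}|f-f_{z^*}|^2d\nu\le CE'. \tag{6.5}$$

Let $U_0=\{z\in U:n(z)\ge D\}$. Since $W(z)\le KM^\beta e^{-n(z)}$ and $|U|\le M^L$,

$$\int_{[U_0]}W\,d\nu=o(1). \tag{6.6}$$

We claim that also

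$$\int_{[U_0]}|f-f_*|^2\,W\,d\nu\le CE'. \tag{6.7}$$

Fix $z\in U_0$. Choose centers within $M/10$ of each of the points $x,z_0,z_1,\dots,z^*$. Take the first to be $v_0$, and the last to be a center belonging to the part $\alpha(z)$ (an endpoint, if that part is a bridge).

Applying (S4) to consecutive centers gives a connected subset of $S$ containing $v_0$ and $z^*$. It lies within $d$-distance $LM$ of the geodesic, hence in $B(x,A)$, and so it has at most $M^L$ points. On it $W\ge1$ and $\lambda\ge L^{-1}e^{-8n(z)/M}$. By (3.3) and (6.2),
$$W(z)|f_{z^*}-f_*|^2\le CM^Le^{-n(z)+8n(z)/M}E'\le CM^Le^{-D/2}E'.$$
The sum over $U_0$ is at most $o(1)E'$. With (6.5), this proves (6.7).

### 6.3. Verification of (G1)

For $z\in U\setminus U_0$, the part $\alpha(z)$ meets $B(x,12M)$. There are at most $L$ such parts, each of mass at most 1. Together with (6.6), this gives $m'([U])\le L$.

The island at $v_0$ has mass 1. Cells not contained in $B(x,M)$ are at $\rho$-distance at least $M/4$ from it, so they contribute $o(1)$ to that mass. Hence $m'(B(x,M))\ge1/2$.

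### 6.4. Verification of (G2)

Since $m\le\nu$, estimates (6.5) and (6.7) give

$$\int_{[U]}|f-f_*|^2dm'\le CM^{-\beta}E'+2\sum_\alpha m_\alpha\max_{s\in S_\alpha}|f_s-f_*|^2, \tag{6.8}$$

where the sum is over the at most $L$ parts meeting $B(x,12M)$.

Put $O_\alpha=\max_{s,s'\in S_\alpha}|f_s-f_{s'}|^2$. Since $W\ge t_\alpha$ on $S_\alpha$, (3.3) and (6.3) give $O_\alpha\le C|S_\alpha|t_\alpha^{-1}E'$. For an island in $B(x,LM)$ this is at most $o(1)E'$. For each part in the sum, (5.4) gives
$$m_\alpha O_\alpha\le C|S_\alpha|^2M^{-\beta}E'\le CM^{2\theta-\beta}E'=o(1)E'.$$

Each such part contains a point $s$ of an island centered in $B(x,13M)$. By (6.4) and the bound for islands, $|f_s-f_*|^2\le LE'$. Since $m_\alpha\le1$, (6.8) becomes

$$\int_{B(x,10M)}|f-f_*|^2dm'\le LE'. \tag{6.9}$$

### 6.5. Verification of (G3)

Put $s_v=1$ if $d(x,v)\le3M/2$, and $s_v=0$ otherwise. On $\Omega=\bigcup_v[J_v]\cup\bigcup_e[T_e]$ define
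$$h=s_v\ \text{ on }[J_v],\qquad h=s_vh_e+s_{v'}(1-h_e)\ \text{ on }[T_e],\quad e=vv'.$$
These definitions agree on overlaps. Each $[J_v]$ and $[T_e]$ lies within $M/10$ of its center or centers. So $h=1$ on $\Omega\cap B(x,M)$, and $h=0$ on $\Omega\setminus B(x,2M)$.

By (5.3),
$$1_\Omega W\,d\Gamma(h)=\sum_{e=vv':\ s_v\ne s_{v'}}d\Gamma_e(h_e).$$
The sum has at most $L$ terms, all from bridges in $B(x,2M)$.

Let $\eta=\bar u$ and $\xi=\bar w$, where
$$u=\min\{1,(2D+1-\rho(\cdot,S))_+/D\},\qquad w=\min\{1,(8-5d(x,\cdot)/M)_+\}.$$
The function $\eta$ equals 1 on cells with $\rho(z,S)\le D$, and vanishes on cells with $\rho(z,S)\ge2D+2$. All cells with $\rho(z,S)\le3D$ lie in $\Omega$. Therefore
$$\phi=\eta h+(1-\eta)\xi$$
is a well-defined test function. It is independent of $f$ and satisfies $1_{B(x,M)}\le\phi\le1_{B(x,2M)}$.

Both $u$ and $w$ change by at most $1/D$ between neighbors. Also, every $z\in U$ with $\rho(z,S)>D$ belongs to $U_0$. The product rule and (3.5) give
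$$W\,d\Gamma(\phi)\le3\sum_{e=vv':\ s_v\ne s_{v'}}d\Gamma_e(h_e)+CD^{-2}\,1_{[U_0]}W\,d\nu .$$
By (6.6), this measure has mass at most $L$. By Lemma 6.1, (6.4) and (6.7),
$$\int|f-f_*|^2\,W\,d\Gamma(\phi)\le(L+CD^{-2})E'\le LE'.$$
Finally, (6.9) and $m'(B(x,M))\ge1/2$ give $f_*^2\le L\big(E'+\int_{B(x,10M)}f^2dm'\big)$. This proves (G3) with a structural constant.

### 6.6. Smoothing

Put $\psi_z=(1-d(z,\cdot))_+$ and
$$\log\widetilde W=\frac{\sum_z\psi_z\log W(z)}{\sum_z\psi_z}.$$
The denominator is at least $1/2$, and $\log W$ is 1-Lipschitz for $\rho$. Hence (2.1) holds with a structural constant, and $e^{-1}\le\widetilde W/W\le e$ almost everywhere. Replacing $W$ by $\widetilde W$ changes the constants in (G1)–(G3) by a factor of at most $e^2$. This proves Proposition 2.2. ∎

## 7. Proof of Theorem 1

### 7.1. Iteration on a cable space

Return to the original metric of $Y$, and put $\tilde d=\max(d,d^{2/\beta})$. This is a metric, and it agrees with $d$ on the vertices.

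**Proposition 7.1.** *There is a continuous weight $\omega>0$ on $Y$ such that the form $\int|f'|^2\omega\,dy$ on $L^2(\omega\,dy)$ satisfies HK(β) for $\tilde d$, with structural constants. The oscillation of $\log\omega$ on each edge is at most $L$.*

The domain of the form is the closure of the compactly supported test functions, so the form is regular and strongly local.

*Proof.* For $r\le60$, the length of $B(x,r)$ is comparable to $r$. By (Ch), any two of its points are joined by a path of length at most $Lr$. The squared oscillation of $f$ on this ball is therefore at most $Lr\int_{B(x,Lr)}|f'|^2dy$. Using Lipschitz cutoffs, we see that $\omega_0=1$ is $(K_1,A)$-good at scale 6 for a structural $K_1$ and all $A\ge K_1$.

Fix $K=\max(K_0,K_1)$, and fix a large $M$ as in Proposition 2.2. Now $M$ and $A$ are structural. Put $r_k=6M^k$. By induction we obtain weights $\omega_{k+1}=\widetilde W_k\omega_k$ such that $\omega_k$ is $(K,A)$-good at scale $r_k$.

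By (2.1) and (Ch), for $j\ge k$ the oscillation of $\log\widetilde W_j$ on any ball of radius $Ar_k$ is at most $LM^{k-j}$. Fix $o\in Y$. The product
$$\omega=\prod_{j\ge0}\frac{\widetilde W_j}{\widetilde W_j(o)}$$
converges locally uniformly. On every ball of radius $Ar_k$, the oscillation of $\log(\omega/\omega_k)$ is at most $L$.

Let $d\mu=\omega\,dy$. Condition (G1) at scale $r_k$, together with (D), gives $\mu(B(x,r_{k+1}))\le L\mu(B(x,r_k))$.

Conditions (G2) and (G3) involve only the ball $B(x,Ar_k)$, and they are unchanged when the weight is multiplied by a constant. They therefore pass from $\omega_k$ to $\omega$. For $r\ge6$, apply them at the least $r_k\ge r$. For $r\le6$, use the first paragraph of this proof.

We obtain volume doubling, and the Poincaré and cutoff inequalities with time scale $\max(r^2,r^\beta)$ for $d$. Since $\tilde d^{\,\beta}=\max(d^2,d^\beta)$, these give volume doubling, PI(β) and CS(β) for $\tilde d$. Apply Theorem A. ∎

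### 7.2. Passage to the limit

Let $X$ be complete and doubling, so that closed balls are compact. Choose $\theta$ with $\theta(X)<\theta<\beta/2$, and apply Lemma 2.1.

Fix $o\in X$ and small numbers $\varepsilon_n\downarrow0$. Let $X_n\ni o$ be a maximal $\varepsilon_n$-separated set. Join its points at distance at most $3\varepsilon_n$, and let $Y_n$ be the cable space built from $(X_n,d/\varepsilon_n)$.

The spaces $Y_n$ satisfy (D) and (Ch) with uniform constants. Condition (D) follows from that of $X$ and the bound on vertex degrees. For (Ch), work in the rescaled metric. If $r\ge3$, move the points of an $r/3$-chain in $X$ to nearest vertices. If $r<3$ and $R\ge1$, do this with a 1-chain and subdivide the resulting path of edges. If $R<1$, subdivide a shortest path.

Apply Proposition 7.1 to $Y_n$, and give it the metric $d_n=\varepsilon_n\tilde d$. This metric agrees with $d$ on $X_n$, and $X_n$ is $2\varepsilon_n$-dense in $Y_n$. After rescaling time and measure, we obtain conservative heat kernels $p^n$ and measures $\mu_n$ satisfying HK(β) uniformly, with $\mu_n(B(o,1))=1$.

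Let $\pi_n:Y_n\to X_n$ be a Borel nearest-vertex map. It distorts distances by at most $4\varepsilon_n$. Write $x_n\to x$ if $x_n\in Y_n$ and $\pi_nx_n\to x$.

Along a subsequence, $(\pi_n)_*\mu_n$ converges vaguely to a Radon measure $\mu$. If $x_n\to x$, then
$$V(x,r/2)\le\liminf_n\mu_n(B(x_n,r))\le\limsup_n\mu_n(B(x_n,r))\le V(x,2r).$$
Hence $\mu$ is nonzero and doubling, and all four quantities are comparable.

By Theorem A, the functions $p_t^n(x,y)$ are uniformly bounded and equicontinuous when $t$ lies in a compact subset of $(0,\infty)$ and $x,y$ are at bounded distance from $o$. A diagonal argument gives a further subsequence and a continuous symmetric kernel $p$ on $X$ such that
$$p_t^n(x_n,y_n)\to p_t(x,y)\qquad\text{whenever }x_n\to x,\ y_n\to y.$$
This kernel satisfies (1.1) and (1.2).

Volume doubling and (1.1) give the uniform tail bound

$$\int_{d_n(x,y)>R}p^n_t(x,y)\,d\mu_n(y)\le C\exp\big(-c(R^\beta/t)^{1/(\beta-1)}\big), \tag{7.1}$$

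and the same bound holds for $p$. We may therefore pass to the limit in the Chapman–Kolmogorov equation and in $\int p_t^n(x,y)\,d\mu_n(y)=1$.

Thus $p$ defines a conservative symmetric Markov semigroup $P_t$. For $f\in C_c(X)$, the tail bound shows that $P_tf\in C_0(X)$, and that $P_tf\to f$ uniformly and in $L^2$ as $t\downarrow0$. Let $(\mathcal E,\mathcal F)$ be the associated Dirichlet form.

The span of the functions $P_tf$, with $t>0$ and $f\in C_c(X)$, is dense in both $\mathcal F$ and $C_0(X)$. For $u$ in this span, the functions $u-((-\delta)\vee u\wedge\delta)$ have compact support and converge to $u$ in both norms as $\delta\downarrow0$. So the form is regular.

Suppose that $f,g\in\mathcal F$ have compact support, and that $f$ is constant on the $\delta$-neighborhood of the support of $g$. Then
$$\mathcal E(f,g)=\lim_{t\downarrow0}\frac1t\iint_{d(x,y)\ge\delta}(f(x)-f(y))\,g(x)\,p_t(x,y)\,d\mu(x)\,d\mu(y)=0,$$
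by Cauchy–Schwarz and the tail bound. So the form is strongly local. This proves Theorem 1(a).

### 7.3. Necessity

A space carrying a doubling measure is doubling. By Theorem A, HK(β) implies PI(β) and the capacity upper bound. Under these conditions and volume doubling, Murugan [Mu1, Theorem 1.6] proves
$$N_r(x,y)^2\le C(d(x,y)/r)^\beta\qquad(0<r\le d(x,y)).$$
Hence $\beta\ge2\theta(X)$. ∎

## 8. The corollaries and the endpoint

**Proof of Corollary 2.** A quasiconvex space has $\theta(X)=1$, so Theorem 1 gives HK(β) for every $\beta>2$.

For the off-diagonal lower bound we use the standard chaining argument. Divide a curve of length at most $Cd(x,y)$ from $x$ to $y$ into $n$ equal pieces, where $n$ is a large constant multiple of $1+(d(x,y)^\beta/t)^{1/(\beta-1)}$. Apply (1.2) at time $t/n$ between balls of radius $c'(t/n)^{1/\beta}$ around consecutive division points. Chapman–Kolmogorov and doubling give $p_t(x,y)\ge e^{-Cn}/V(x,t^{1/\beta})$. Thus 1 implies 3, which implies 2.

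Conversely, two-sided estimates imply $N_r(x,y)\le C(1+d(x,y)/r)$ by [Mu1, Corollary 1.8]. A proper space with this property is bi-Lipschitz equivalent to a geodesic space [KM1, Proposition A.1], and hence is quasiconvex. ∎

**Proof of Corollary 3.** Assume bounded turning, and let $d(x,y)\le R$. Take an $R/2$-chain with the fewest steps from $x$ to $y$ inside a continuum of diameter at most $CR$. Its even-indexed points are $R/2$-separated, so by doubling it has a bounded number of steps. Iterating gives $\theta(X)<\infty$.

Theorem 1 shows that 2 implies 3, and Theorem A shows that 3 implies 4. Finally, Barlow, Chen and Murugan [BCM] prove that a complete doubling space carrying a diffusion with the elliptic Harnack inequality is quasi-arc connected. In particular it has bounded turning. ∎

**Proof of Corollary 4.** The cable space of $G$ is geodesic and doubling, so Proposition 7.1 applies with $\theta=1$. Put
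$$c_{uv}=\Big(\int_{uv}\omega^{-1}dy\Big)^{-1}\asymp\omega(u).$$
Degrees are bounded, so transition probabilities along edges are bounded below. Volumes of balls of radius at least 1 are comparable in the graph and in the cable space.

Extending a function harmonically along each edge preserves its energy. Thus harmonic functions and effective resistances agree in the two settings. By Theorem A, the graph satisfies volume doubling and the elliptic Harnack inequality, and its annuli have resistance comparable to $r^\beta/V(x,r)$. These conditions imply the stated estimates by Grigor'yan and Telcs [GrT, Theorem 3.1]. ∎

**Proof of Corollary 5.** Take a diffusion with HK(β), where $\beta>\max(\alpha,2\theta(X))$. Its measure is reverse doubling, since $X$ is connected and unbounded. Chaining a bounded number of times, using (Ch) with $\theta<\beta$, extends (1.2) to $d(x,y)\le t^{1/\beta}$.

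Under these hypotheses, [GT, Theorem 3.11] gives the stated estimate for the process subordinated with Laplace exponent $s\mapsto s^{\alpha/\beta}$. ∎

**The endpoint can fail.** The Vicsek tree is compact, doubling and quasiconvex. Its diagonal $\gamma$ is porous in the tree, so it is null for every doubling measure.

Let $f(y)$ be the position along $\gamma$ at which the arc from $y$ first meets $\gamma$. This function is Lipschitz, nonconstant, and locally constant off $\gamma$. Under HK(2), the quantity
$$t^{-1}\int(f(x)-f(y))^2p_t(x,y)\,d\mu(y)$$
would be uniformly bounded, and would tend to zero as $t\downarrow0$ for $x\notin\gamma$. Dominated convergence would give $f\in\mathcal F$ and $\mathcal E(f,f)=0$, contradicting PI(2). So the strict inequality in Theorem 1(a) cannot be dropped.
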